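\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ud}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Exponential instability of vortex rings]{Exponential instability of steady vortex rings of arbitrary cross-section}
\author{Claude}
\date{Autonomous unpublished manuscript}
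\keywords{Euler equations, vortex rings, short-wave instability, Hill's equation, monodromy}
\subjclass[2020]{Primary 35Q31; Secondary 76B47, 34B30}

\begin{document}

\begin{abstract}
We consider three-dimensional perturbations of steady axisymmetric Euler flows. We prove that every swirl-free vortex ring with a smooth core of non-vanishing vorticity is linearly exponentially unstable under isovortical perturbations of the core, whatever its thickness and vorticity profile. We obtain the same conclusion for swirl of any strength at every non-degenerate centre, unless the centre is circular and the swirl vanishes there. This exception cannot be removed: we construct an analytic vortex in a solid torus in which no short wave grows exponentially.
\end{abstract}

\maketitle

\section{Introduction}
Let $u$ be a smooth solution of the steady Euler equations
\[
 u\cdot\nabla u+\nabla p=0,\qquad \dive u=0,
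\]
in a region of $\RR^3$, and let $\omega=\curl u$. We assume that $u$ is \emph{axisymmetric}, so that in cylindrical coordinates
\[
 u=-\frac{\partial_z\psi}{r}\,e_r+u_\theta\, e_\theta+\frac{\partial_r\psi}{r}\,e_z,
\]
where the \emph{stream function} $\psi$ and the \emph{swirl} $u_\theta$ depend only on $(r,z)$. In the frame moving with it, a vortex ring is a flow of this kind in which closed level curves of $\psi$ surround a local extremum. We call the extremum a \emph{centre}, and its orbit under rotations the \emph{central circle}. For the existence of rings see \cite{FB,Norbury,Moffatt}.

A perturbation of short wavelength, with wave vector $\xi\neq0$ and amplitude $b$, is governed by the \emph{amplitude system}
\begin{equation}\label{eq:bas}
 \dot x=u(x),\qquad \dot\xi=-(\nabla u)^t\xi,\qquad
 \dot b=-(\nabla u)b+2\,\frac{\xi\cdot(\nabla u)b}{|\xi|^2}\,\xi,\qquad \xi\cdot b=0,
\end{equation}
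see \cite{FV91,LH91,Vishik}. The quantity $\xi\cdot\omega$ is conserved. We call an invariant set \emph{unstable} if \eqref{eq:bas} has a solution with $x(0)$ in this set such that, for some $c,\sigma>0$,
\begin{equation}\label{eq:unst}
 \xi\cdot\omega\neq0\qquad\text{and}\qquad |b(t)|\geq c\,e^{\sigma t},\quad t\geq0.
\end{equation}
The first condition ensures that the perturbation is isovortical, that is, obtained by displacing the vortex lines. It excludes the growth at hyperbolic stagnation points of the irrotational flow around the ring, which says nothing about the ring itself.

The stability of vortex rings has been discussed since Kelvin \cite{Kelvin}. Several rings are orbitally stable under axisymmetric perturbations \cite{Choi,Cao}. A large class of straight vortex columns admits no exponential growth even in three dimensions \cite{GS}. On the other hand, asymptotic expansions predict that thin rings are unstable \cite{WT,FH}. The question is whether \emph{every} ring is exponentially unstable, or whether the shape, the vorticity profile or the swirl can prevent this. To our knowledge it has remained open.

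What is known depends on the matrix $S=r^{-1}\nabla^2\psi$ at the centre. If $S\neq0$, there are three cases.
\begin{enumerate}[I.]
\item The centre is \emph{elliptic}: $\det S>0$ and $S$ is not a multiple of $\Id$. Without swirl this is the classical elliptic instability, see \cite{Pier,Bayly,Waleffe,LH91}. Swirl tilts the local streamlines. Such tilted flows have been studied by expansions and numerically, see e.g. \cite{Kerswell}.
\item The centre is \emph{circular}: $S$ is a multiple of $\Id$. Without swirl nothing grows on the central circle. For thin rings, Hattori and Fukumoto \cite{HF,FH} found by an expansion in the thickness an instability caused by the curvature of the vortex lines.
\item The centre is \emph{parabolic}: $\det S=0$, and the linearized meridional flow is a Jordan block. We know of no result on exponential growth in this case.
\end{enumerate}

Our first result answers the question for flows without swirl, in all three cases. It is proved as Theorem \ref{thm:noswirl}.

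\begin{mainthm}\label{thm:A}
Suppose that $u_\theta\equiv0$. Let $\mathcal D$ be a closed topological disc in the half-plane $r>0$, bounded by a closed streamline, on which $\omega$ does not vanish. Then the solid torus generated by $\mathcal D$ is unstable.
\end{mainthm}

There is no small parameter here, and no monotonicity, convexity or non-degeneracy assumption. The next result allows swirl, see Theorem \ref{thm:centre}.

\begin{mainthm}\label{thm:B}
The central circle of an elliptic centre is unstable for every value of the swirl. The central circle of a circular centre is unstable whenever $u_\theta\neq0$ on it.
\end{mainthm}

Among non-degenerate centres, this leaves a circular one at which the swirl vanishes, although it does not vanish identically nearby. Such a vortex can escape the instability, see Theorem \ref{thm:neutral}.

\begin{mainthm}\label{thm:C}
There is a real-analytic axisymmetric steady flow in a closed solid torus, tangent to the boundary, with the following properties. Its vorticity vanishes nowhere, the only critical point of $\psi$ is a circular centre, and every solution of \eqref{eq:bas} satisfies
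\[
 \limsup_{t\to\infty}\frac1t\log|b(t)|\leq0 .
\]
\end{mainthm}

To state the consequences for the Euler equations, suppose that $u$ is either a bounded Lipschitz steady flow in $\RR^3$, or a smooth steady flow in a smooth bounded domain, tangent to the boundary. Let $\mathbf P$ be the Leray projection. The operator $Lv=-\mathbf P(u\cdot\nabla v+v\cdot\nabla u)$ generates a group $e^{tL}$ on the complex solenoidal fields in $L^2$. For an open set $\mathcal O$, the isovortical perturbations generated in $\mathcal O$ form the space
\[
 \mathcal X_{\mathcal O}=\overline{\big\{\mathbf P(Z\times\omega): Z\in C_c^\infty(\mathcal O),\ \dive Z=0\big\}}\subset L^2 .
\]

\begin{mainthm}\label{thm:D}
Suppose that $u$ is smooth in a neighbourhood $\mathcal O$ of a solid torus as in Theorem \ref{thm:A}, or of a circle as in Theorem \ref{thm:B}. Then there is $\sigma>0$ such that the essential spectral radius of $e^{tL}$ is at least $e^{\sigma t}$ for all $t>0$. Moreover, for all $v$ in a residual subset of $\mathcal X_{\mathcal O}$,
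\[
 \limsup_{t\to\infty}\frac1t\log\|e^{tL}v\|_{L^2}\geq\sigma .
\]
\end{mainthm}

Theorem \ref{thm:D} follows from Theorems \ref{thm:A} and \ref{thm:B} by the usual construction of geometric optics. We make no claim about isolated eigenvalues or nonlinear instability, and we do not treat parabolic centres with swirl.

We now compare these results with earlier work. The amplitude system on the invariant tori of a ring was analysed by Lifschitz and Hameiri \cite{LH93} and by Friedlander and Vishik \cite{FV92}. Their criteria for exponential growth are sufficient conditions, which have to be checked for the flow at hand. Growth rates of particular fat rings were computed in \cite{LSB,HH}, and in \cite{HH} they were seen to decrease as the swirl increases. Example \ref{ex:hicks} shows that no amount of swirl stabilizes the spherical vortex. Recently, Dai \cite{Dai} proved exponential growth for compactly supported flows of Gavrilov type, using a special torus created by the cut-off. The instability of rings in \cite{GJZ} is due to filamentation, and the unstable modes of \cite{AO} concern straight columns.

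The proofs of Theorems \ref{thm:A} and \ref{thm:B} use one-parameter families of periodic $2\times2$ systems. If no member of such a family is hyperbolic, then all the instability intervals it meets have collapsed. This is the coexistence problem for Hill's equation \cite{MW}. On the central circle we rule out coexistence by passing to complex time and factoring the monodromy over the complex zeros of $\xi\cdot\xi$. At a circular centre we show that the resonance of \cite{HF} occurs on small streamlines of every swirl-free ring, with a coefficient independent of the ring. At a parabolic centre we blow up the flow at the tips of the streamlines. Stability makes the Weyl functions reflectionless, which is incompatible with the limit equation. The idea that this property survives limits comes from the spectral theory of Jacobi and Schr\"odinger operators, see \cite{Remling}.

Section \ref{sec:prelim} collects the tools. Theorem \ref{thm:B} is proved in Section \ref{sec:centre}, Theorem \ref{thm:A} in Section \ref{sec:noswirl}, Theorem \ref{thm:C} in Section \ref{sec:neutral}, and Theorem \ref{thm:D} in Section \ref{sec:wkb}. Section \ref{sec:ex} gives examples.

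\subsection*{Notation}
A dot denotes the derivative in $t$. The product $k\cdot l=\sum_j k_jl_j$ is bilinear, also for complex vectors. We write $(\nabla u)_{ij}=\partial_ju_i$ and
\[
 J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \Delta^*=\partial_r^2-r^{-1}\partial_r+\partial_z^2 .
\]

\section{Preliminaries}\label{sec:prelim}

\subsection{The vorticity amplitude}
For a solution of \eqref{eq:bas} put $w=\xi\times b$. A traceless matrix $A$ satisfies $A^t\xi\times b+\xi\times A^tb=-A(\xi\times b)$. Since also $(\nabla u-(\nabla u)^t)b=\omega\times b$, we get
\begin{equation}\label{eq:w}
 \dot w=(\nabla u)w+(\xi\cdot\omega)\,b,\qquad b=-\frac{\xi\times w}{|\xi|^2}.
\end{equation}
Without its last term, the first equation is the variational equation of $\dot x=u(x)$. The equation for $\xi$ is the adjoint of the variational equation. Both can therefore be written in any coordinates.

\subsection{Axisymmetric flows}
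In the $(r,z)$-plane the velocity is $r^{-1}J\nabla\psi$. We set
\[
 \varpi=-\omega\cdot e_\theta=r^{-1}\Delta^*\psi ,
\]
so that $\varpi=\tr S$ at a centre. The function $ru_\theta$ is a first integral, and so is $\varpi/r$ when $u_\theta\equiv0$. The gradient of a first integral vanishes at a non-degenerate centre. If $C$ and $H$ are functions of one variable and
\begin{equation}\label{eq:gs}
 \Delta^*\psi=r^2H'(\psi)-C(\psi)C'(\psi),
\end{equation}
then $\psi$ and $u_\theta=C(\psi)/r$ define a steady flow, with $\omega=C'(\psi)u-H'(\psi)\partial_\theta$.

Instability is preserved by isometries, by dilations, and by multiplying $u$ by a positive constant. The reflection $z\mapsto-z$ changes the sign of $\varpi$. We may thus assume that $\varpi>0$ at the centre.

\subsection{Periodic systems}
Consider a real, traceless, periodic $2\times2$ system with monodromy $M$. If $|\tr M|>2$, it has a solution of norm at least $ce^{\sigma t}$ for some $c,\sigma>0$. For a line $\ell\subset\RR^2$, let $\Theta(\ell)$ be the increment over one period of the polar angle of a non-zero solution starting in $\ell$.

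\begin{lemma}\label{lem:cross}
Suppose that the system depends continuously on a parameter in an interval, and that $|\tr M|\leq2$ throughout. Let $n$ be an integer. If $\Theta$ takes a value smaller than $n\pi$ for one parameter and a value larger than $n\pi$ for another, then for some parameter $\Theta\equiv n\pi$ and $M=(-1)^n\Id$.
\end{lemma}
\begin{proof}
A line $\ell$ is invariant under $M$ exactly when $\Theta(\ell)\in\pi\mathbb Z$. Suppose that for a fixed parameter $\Theta-n\pi$ takes both signs. Then it has two zeros on the projective line, so $M$ has two real eigenlines. As $\det M=1$ and $|\tr M|\leq2$, we get $M=\pm\Id$. But then $\Theta$ is constant, a contradiction.

Hence the parameter sets $\{\max\Theta\leq n\pi\}$ and $\{\min\Theta\geq n\pi\}$ cover the interval. They are closed and non-empty, so they intersect.
\end{proof}

\subsection{Fuchsian singularities}\label{sec:fuchs}
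We use the following facts from \cite[Chapter 4]{CL} about a $2\times2$ system $\zeta Y'=A(\zeta)Y$ with $A$ holomorphic near $0$. Let $s_1,s_2$ be the eigenvalues of $A(0)$, called the exponents, with $\Re s_1\geq\Re s_2$.
\begin{enumerate}[(a)]
\item The local monodromy has eigenvalues $e^{2\pi is_1}$ and $e^{2\pi is_2}$.
\item There is a solution $\zeta^{s_1}h(\zeta)$ with $h$ holomorphic and $h(0)\neq0$.
\item Single-valued solutions are meromorphic, and formal Laurent series solutions converge.
\item If $A(0)$ is nilpotent, there is a fundamental matrix $G(\zeta)\zeta^{A(0)}$ with $G$ holomorphic and $G(0)=\Id$.
\end{enumerate}

\section{The central circle}\label{sec:centre}
In this section the centre is non-degenerate. Along the central circle we use the positively oriented frame $(e_r,e_z,-e_\theta)$. Since $\nabla(ru_\theta)=0$ there, we have $\omega=(0,0,\varpi)$. The variational equation for a vector $(W,W_3)\in\RR^2\times\RR$ reads
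\[
 \dot W=JSW,\qquad \dot W_3=\gamma\cdot W,\qquad\text{where}\quad \gamma=-r\nabla(u_\theta/r)=(2u_\theta/r,\,0).
\]
After rescaling time and rotating the first two vectors of the frame, we have
\[
 S=\operatorname{diag}(a,a^{-1}),\qquad a\geq1,\qquad \varpi=a+a^{-1}.
\]
Define $c\in\RR^2$ by $SJc=\gamma$. Then $a=1$ means that the centre is circular, and $c=0$ means that the swirl vanishes at the centre.

A wave vector $\xi=(k,1)$ evolves by $\dot k=SJ(k-c)$, and $\xi\cdot\omega=\varpi\neq0$. For $R\geq0$ we take
\[
 k(t)=c+R(a\cos t,\sin t),\qquad d=1+k\cdot k .
\]
Write $b=(h,q)$ and $\beta=h-qk$. The first two components of $w$ form the vector $J\beta$, and $\xi\cdot b=0$ is equivalent to $q=-k\cdot\beta/d$. By \eqref{eq:w}, $\dot\beta=SJ\beta-\varpi Jh$. Since $SJ+JS=\varpi J$, this becomes
\begin{equation}\label{eq:beta}
 \dot\beta=J\Big(\varpi\,\frac{kk^t}{d}-S\Big)\beta .
\end{equation}
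In terms of $h$ and $q$ the same system is
\begin{equation}\label{eq:hq}
 \dot h=-JSh-q\,SJc+\dot q\,k,\qquad k\cdot h+q=0 .
\end{equation}
For real $t$ the norms of $\beta$ and $b$ are comparable. Thus Theorem \ref{thm:B} is a consequence of the following statement.

\begin{theorem}\label{thm:centre}
Let $a\geq1$ and $c\in\RR^2$, and let $M(R)$ be the monodromy of \eqref{eq:beta} over $[0,2\pi]$. If $a>1$ or $c\neq0$, then $|\tr M(R)|>2$ for some $R\geq0$.
\end{theorem}
\begin{proof}
Suppose that $|\tr M(R)|\leq2$ for all $R\geq0$.

\begin{claim}\label{clm:two}
There are $R_0,R_1>0$ such that $M(R_0)=\Id$ with $\Theta\equiv0$, and $M(R_1)=-\Id$.
\end{claim}
For $R=0$ the system is $\dot\beta=JS_0\beta$ with a constant symmetric matrix $S_0$. Our assumption gives $\det S_0\geq0$. The form $S_0$ is negative on non-zero vectors orthogonal to $c$, so it is negative semi-definite and non-zero. The angular velocity of a solution is $\beta\cdot S_0\beta/|\beta|^2$. Hence $\Theta$ takes a negative value.

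Let $n=(a\cos t,\sin t)$. As $R\to\infty$, the matrix in \eqref{eq:beta} converges uniformly to $J(\varpi nn^t/|n|^2-S)$. The limit system has the solution $n$, whose angle increases by $2\pi$. So $\Theta$ takes a value larger than $\pi$ for large $R$, and the claim follows from Lemma \ref{lem:cross}.

\medskip
For $R>0$ we introduce $\zeta=2e^{it}/R$. Then $\frac{\mathrm d}{\mathrm dt}=i\zeta\frac{\mathrm d}{\mathrm d\zeta}$ and
\[
 k=\zeta^{-1}\kappa+c+\tfrac14R^2\zeta\,\overline\kappa,\qquad \kappa=(a,i).
\]
Real times correspond to the boundary of the disc $\mathbb D=\{|\zeta|<2/R\}$. The singular points of \eqref{eq:beta} in $\mathbb D$ are the origin and the zeros of $d$. The function $d$ is positive on $\partial\mathbb D$. At the origin it has a pole of order two if $a>1$, and of order one if $a=1$ and $c\neq0$. By the argument principle it has, respectively, two zeros or one zero in $\mathbb D$.

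At a simple zero of $d$ the residue of the system is a non-zero multiple of the nilpotent matrix $Jkk^t\neq0$. By Section \ref{sec:fuchs}(d), the local monodromy is unipotent and different from $\Id$, and the solutions which it fixes are holomorphic at that zero. With a suitable choice of loops,
\[
 M(R)=M_0U,
\]
where $M_0$ is the monodromy around the origin and $U$ is the monodromy around the zeros of $d$.

\medskip
Suppose first that $a=1$. Put $B_\pm=\beta_1\pm i\beta_2$ and $K_\pm=k_1\pm ik_2$. Then $d=1+K_+K_-$, and \eqref{eq:beta} takes the form
\[
 \zeta B_+'=\frac{-B_++K_+^2B_-}{d},\qquad \zeta B_-'=\frac{B_--K_-^2B_+}{d}.
\]
Here $K_+=K_0+O(\zeta)$ with $K_0=c_1+ic_2\neq0$, and $K_-=2/\zeta+O(1)$. For the unknown $(B_+,\zeta B_-)$ the origin is therefore Fuchsian, with residue
\[
 \begin{pmatrix}0&K_0/2\\-2/K_0&1\end{pmatrix}.
\]
The exponents are $(1\pm i\sqrt3)/2$, so $M_0$ has eigenvalues $-e^{\pm\pi\sqrt3}$. But for $R=R_0$ the matrix $M_0=U^{-1}$ is unipotent, a contradiction.

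\medskip
From now on $a>1$. The origin is Fuchsian for \eqref{eq:beta}, with the traceless residue
\[
 -iJ\Big(\varpi\frac{\kappa\kappa^t}{\kappa\cdot\kappa}-S\Big).
\]
This matrix maps $\kappa$ to $-iSJ\kappa=-\kappa$, so the exponents are $\pm1$. Consequently $M_0$ is unipotent, and there is a non-zero solution $\beta^0$ which is holomorphic near the origin and vanishes there. Moreover, $M_0=\Id$ if and only if some solution has a simple pole at the origin.

\begin{claim}\label{clm:log}
For every $R>0$, we have $M_0=\Id$ if and only if
\begin{equation}\label{eq:exc}
 (c_1+iac_2)^2=a^2-1 .
\end{equation}
\end{claim}
Put $F=ah_1+ih_2$ and $G=ah_1-ih_2$. Then \eqref{eq:hq} reads
\begin{align}
 \dot F&=-iF+(a^2c_2-ic_1/a)\,q+\big((a^2-1)\zeta^{-1}+ac_1+ic_2+O(\zeta)\big)\dot q,\label{eq:F}\\
 \dot G&=iG+(a^2c_2+ic_1/a)\,q+\big((a^2+1)\zeta^{-1}+ac_1-ic_2+O(\zeta)\big)\dot q,\label{eq:G}\\
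 0&=\Big(\frac1\zeta+\frac{c_1-iac_2}{2a}\Big)F+\Big(\frac{c_1+iac_2}{2a}+\frac{R^2\zeta}{4}\Big)G+q.\label{eq:con}
\end{align}
Suppose that $\beta$ has a simple pole. Then $q$ is holomorphic at $0$, and $F,G$ have at most simple poles. We denote Laurent coefficients by subscripts.

The order $\zeta^{-2}$ in \eqref{eq:con} gives $F_{-1}=0$, and the order $\zeta^{-1}$ in \eqref{eq:G} gives $G_{-1}=0$. Hence $q_0\neq0$, and we normalize $q_0=1$. The order $\zeta^{-1}$ in \eqref{eq:con} gives $F_0=0$. The constant terms of \eqref{eq:F} and \eqref{eq:G} then give
\[
 q_1=\frac{c_1/a+ia^2c_2}{a^2-1},\qquad G_0=-\frac{2a(c_1+iac_2)}{a^2-1}.
\]
With $E=(c_2+ic_1/a)q_1+2iq_2$, the terms of order $\zeta$ in \eqref{eq:F} and \eqref{eq:G} are
\[
 2iF_1=(a^2-1)E,\qquad 0=(a^2+1)E .
\]
So $F_1=0$, and the constant term of \eqref{eq:con} is exactly \eqref{eq:exc}.

Conversely, assume \eqref{eq:exc}. Take $F=0$, $G=G_0$ and $q=1+q_1\zeta+q_2\zeta^2$, where $q_2$ is determined by $E=0$. Then \eqref{eq:F} and \eqref{eq:G} hold up to $O(\zeta^2)$, and \eqref{eq:con} holds up to $O(\zeta)$. For $\beta=h-qk$ we get $q=-k\cdot\beta/d+O(\zeta^3)$. Thus $\beta$ has a simple pole and solves \eqref{eq:beta} up to $O(\zeta^2)$. No exponent exceeds $1$, so the error can be removed order by order. This proves the claim.

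\begin{claim}\label{clm:triv}
For $R=R_0$ we have $M_0=\Id$.
\end{claim}
Suppose not. Then $U=M_0^{-1}$ is unipotent, and the solutions fixed by $U$ are the multiples of $\beta^0$. We show that $\beta^0$ extends holomorphically to $\overline{\mathbb D}$.

If $d$ has two simple zeros, then $U=(\Id+N_1)(\Id+N_2)$ with non-zero nilpotent $N_1,N_2$. From $\tr U=2$ we get $\tr N_1N_2=0$, so $N_1$ and $N_2$ have the same kernel. This kernel is fixed by $U$, hence it is spanned by $\beta^0$. Thus $\beta^0$ is single-valued and holomorphic at both zeros.

If $d$ has a double zero $\zeta_1$, then $k\cdot k=-1$ at $\zeta_1$. We may therefore use $Jk\cdot\beta$ and $k\cdot\beta$ as unknowns near $\zeta_1$. The only singular term of the resulting system is $\varpi(k\cdot k)(k\cdot\beta)/d$, in the equation for $Jk\cdot\beta$. For the unknowns $Jk\cdot\beta$ and $k\cdot\beta/(\zeta-\zeta_1)$ the system is thus Fuchsian, and its residue has diagonal entries $0$ and $-1$. The exponents are integers, because $U$ is unipotent, and their sum is $-1$. So the larger one is non-negative. It yields a non-zero solution holomorphic at $\zeta_1$, which must be a multiple of $\beta^0$.

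Now restrict $\beta^0$ to $\partial\mathbb D$. The real solutions $\Re\beta^0$ and $\Im\beta^0$ are independent. Otherwise a non-zero multiple of $\beta^0$ would be real on $\partial\mathbb D$, hence constant, hence zero. So they are the columns of a loop in $\operatorname{GL}(2,\RR)$. As $\Theta\equiv0$, the first column has winding number zero, and the loop is contractible. Its first row, which is the complex function $\beta^0_1$, then has winding number zero as well. This contradicts $\beta_1^0(0)=0$, and the claim is proved.

\medskip
Claims \ref{clm:log} and \ref{clm:triv} give \eqref{eq:exc}, that is, $c_2=0$ and $c_1^2=a^2-1$. Therefore
\[
 d=(a+c_1R\cos t)^2+R^2,
\]
and for every $R>0$ the two zeros of $d$ in $\mathbb D$ are distinct. Take $R=R_1$. By Claim \ref{clm:log} we again have $M_0=\Id$, so $-\Id=U_1U_2$ with unipotent $U_1,U_2$. Then $2=\tr U_1=-\tr U_2^{-1}=-2$, which is absurd.
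\end{proof}

\section{Flows without swirl}\label{sec:noswirl}
Throughout this section $u_\theta\equiv0$.

\subsection{Hill's equation}
Consider a closed streamline on which $\varpi\neq0$. Write the velocity along it as $v\tau$, where $v>0$ and $\tau=(\cos\chi,\sin\chi)$. Reductions of the following kind go back to \cite{LH93}.

\begin{lemma}\label{lem:hill}
Let $\mu\in\RR$ and
\begin{equation}\label{eq:hill}
 \frac{\mathrm d}{\mathrm dt}(P\dot y)+Qy=0,\qquad P=\frac1{(rv)^2}+\mu^2r^2,\qquad Q=\frac{2\varpi\dot\chi}{(rv)^2}.
\end{equation}
If the monodromy of \eqref{eq:hill} satisfies $|\tr M|>2$, then the streamline is unstable.
\end{lemma}
\begin{proof}
Put $n=J\tau$. Since $\theta$ and $\psi$ are first integrals,
\[
 \xi=\nabla\theta-\mu\nabla\psi=r^{-1}e_\theta+\mu rv\,n
\]
solves the second equation of \eqref{eq:bas}. Moreover $\xi\cdot\omega=-\varpi/r\neq0$. We have
\[
 (\nabla u)\tau=\frac{\dot v}{v}\tau+\dot\chi n,\qquad
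 (\nabla u)n=(\dot\chi-\varpi)\tau-\Big(\frac{\dot v}v+\frac{\dot r}r\Big)n,\qquad
 (\nabla u)e_\theta=\frac{\dot r}re_\theta .
\]
Write the equation for $b$ as $\dot b+(\nabla u)b=\wp\,\xi$ with a scalar $\wp$. Its components are
\[
 \frac{\mathrm d}{\mathrm dt}(vb_\tau)=\varpi vb_n,\qquad
 \frac{\mathrm d}{\mathrm dt}\Big(\frac{b_n}{rv}\Big)=-\frac{2\dot\chi b_\tau}{rv}+\mu\wp,\qquad
 \frac{\mathrm d}{\mathrm dt}(rb_\theta)=\wp .
\]
The constraint $\xi\cdot b=0$ gives $rb_\theta=-\mu r^3vb_n$. We eliminate $\wp$ and use that $\varpi/r$ is constant. This gives \eqref{eq:hill} for $y=vb_\tau$. The map $b\mapsto(P\dot y,y)$ is a periodic linear isomorphism, which proves the lemma.
\end{proof}

\subsection{Circular centres}
\begin{proposition}\label{prop:circ}
Every sufficiently small closed streamline around a circular centre is unstable.
\end{proposition}
\begin{proof}
We normalize so that the centre is $(1,0)$, with $\psi=0$ and $S=\Id$ there. Let $r-1=\rho\cos\alpha$ and $z=\rho\sin\alpha$. Since $\varpi/r$ is a first integral, $\Delta^*\psi=r^2(2+O(\rho^2))$. Hence the cubic part $\psi_3$ of $\psi$ satisfies $(\partial_r^2+\partial_z^2)\psi_3=5(r-1)$, and
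\[
 \psi=\tfrac12\rho^2+\tfrac58\rho^3\cos\alpha+\rho^3(A\cos3\alpha+B\sin3\alpha)+O(\rho^4).
\]
Consider the streamline $\psi=\varepsilon^2/2$. Its period is $2\pi+O(\varepsilon^2)$, and we rescale time to make it $2\pi$. We may assume that $\alpha=t+O(\varepsilon)$. Let $\equiv$ denote equality up to $O(\varepsilon^2)$ and multiples of $\varepsilon\cos3t$ and $\varepsilon\sin3t$. Then
\[
 \rho/\varepsilon\equiv1-\tfrac58\varepsilon\cos t,\qquad r\equiv1+\varepsilon\cos t,\qquad
 rv/\varepsilon=|\nabla\psi|/\varepsilon\equiv1+\tfrac54\varepsilon\cos t .
\]
To first order, the first harmonic of $\rho$ is a translation and does not change the curvature. Therefore $\dot\chi\equiv v/\varepsilon\equiv1+\frac14\varepsilon\cos t$. We multiply \eqref{eq:hill} by $\varepsilon^2$ and put $\lambda=\varepsilon^2\mu^2\in[8,24]$. The new coefficients satisfy
\begin{equation}\label{eq:PQ}
 P\equiv1+\lambda+\big(2\lambda-\tfrac52\big)\varepsilon\cos t,\qquad Q\equiv4-5\varepsilon\cos t .
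\end{equation}

Suppose that, along a sequence $\varepsilon\to0$, we have $|\tr M|\leq2$ for all $\lambda\in[8,24]$. For $\varepsilon=0$ the frequency $2/\sqrt{1+\lambda}$ runs from $\frac23$ to $\frac25$. Lemma \ref{lem:cross}, applied to the system for $(P\dot y,y)$, gives $\lambda_\varepsilon$ for which all solutions are antiperiodic. Necessarily $\lambda_\varepsilon\to15$.

Let $\phi$ be $\cos(t/2)$ or $\sin(t/2)$, and let $y_\varepsilon$ be the solution with the same initial data as $\phi$. Then $y_\varepsilon\to\phi$ in $C^1$. Antiperiodicity gives $\int_0^{2\pi}(P\dot y_\varepsilon\dot\phi-Qy_\varepsilon\phi)\ud t=0$. Using \eqref{eq:PQ} and $\ddot\phi=-\phi/4$, we obtain
\[
 \frac{\lambda_\varepsilon-15}{4}\,(\pi+o(1))
 +\varepsilon\int_0^{2\pi}\Big(\frac{55}2\dot\phi^2+5\phi^2\Big)\cos t\ud t=o(\varepsilon).
\]
The third harmonics drop out because they are orthogonal to $\phi^2$ and $\dot\phi^2$. The integral equals $-15\pi/16$ for the cosine and $15\pi/16$ for the sine. So $(\lambda_\varepsilon-15)/\varepsilon$ tends both to $15/4$ and to $-15/4$, a contradiction.
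\end{proof}

\subsection{Parabolic centres}
Here the periods of the streamlines are unbounded near the centre, and no periodic limit problem is available. We first turn stability into a statement about a single instant of time.

\begin{lemma}\label{lem:weyl}
Let $P_0,P_1,Q$ be real continuous $T$-periodic functions with $P_0,P_1>0$ and $Q\not\equiv0$. Put $P=P_0+\lambda P_1$. Suppose that the monodromy of $\frac{\mathrm d}{\mathrm dt}(P\dot y)+Qy=0$ satisfies $|\tr M(\lambda)|\leq2$ for all $\lambda>0$. Then there is a holomorphic function $m$ on $\CC\setminus(-\infty,0]$, with $\Im m>0$, such that for $\lambda\notin\RR$ the solution with $y(0)=1$ and $(P\dot y)(0)=-m(\lambda)$ satisfies
\[
 \Phi(t):=-\Im(P\dot y\,\overline y)(t)>0,\qquad t\in\RR .
\]
\end{lemma}
\begin{proof}
Every solution satisfies
\begin{equation}\label{eq:flux}
 \dot\Phi=-(\Im\lambda)P_1|\dot y|^2 .
\end{equation}
Let $\lambda\notin\RR$, and let $y$ be a Floquet solution with multiplier $\varrho$. It is not constant, since $Q\not\equiv0$. Hence
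\[
 (1-|\varrho|^2)\Phi(t)=\Im\lambda\int_t^{t+T}P_1|\dot y|^2\neq0 .
\]
So $|\varrho|\neq1$, and in particular $\tr M$ is not constant. Select the multiplier for which $(1-|\varrho|)\Im\lambda>0$. Then $\Phi>0$, and $m=-(P\dot y)(0)/y(0)$ is holomorphic on $\CC\setminus\RR$ with $\Im m>0$.

Let $\lambda_0>0$ be a point where $|\tr M|<2$ and $(\tr M)'\neq0$. Near $\lambda_0$ we can write $\tr M=2\cos\vartheta$, where $\vartheta$ is holomorphic, real on the real axis, and $\vartheta'(\lambda_0)>0$. The selected multiplier equals $e^{i\vartheta}$ on both sides of the axis. Its eigenline is holomorphic in $\lambda$ and is not real at $\lambda_0$. Thus $m$ extends holomorphically across $\lambda_0$. The remaining points of $(0,\infty)$ are isolated, and they are removable because $\Im m\geq0$. Finally, $\Im m>0$ by the open mapping theorem.
\end{proof}

\begin{proposition}\label{prop:par}
Let $x_*$ be a parabolic centre. Suppose that points $x_j\to x_*$ lie on closed streamlines, and that $u(x_j)/|u(x_j)|\to e$ with $e\perp\ker S$. Then the streamline through $x_j$ is unstable for all large $j$.
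\end{proposition}
\begin{proof}
We normalize so that $r=1$ and $\varpi=1$ at $x_*$. Then $Se=e$ and $(JS)^2=0$. The trajectories $x_j(t)$ converge to $x_*$ locally uniformly in $t$. The velocity along a trajectory solves the variational equation. Hence, with $v_j=|u(x_j)|$,
\[
 v_j^{-1}u(x_j(t))\longrightarrow e^{tJS}e=e+tJe\qquad\text{in }C^1_{\mathrm{loc}}(\RR).
\]
We multiply \eqref{eq:hill} by $v_j^2$ and put $\lambda=\mu^2v_j^2$. The coefficients converge locally uniformly to
\begin{equation}\label{eq:limit}
 P=\frac1{1+t^2}+\lambda,\qquad Q=\frac2{(1+t^2)^2}.
\end{equation}
Suppose that the conclusion fails along a subsequence. Lemmas \ref{lem:hill} and \ref{lem:weyl} then provide functions $m_j$ for the rescaled equations.

\begin{claim}\label{clm:m}
For every $s>1$,
\[
 \limsup_{j\to\infty}\Big|m_j(\pm is)\pm\frac\pi2\Big|\leq\frac{\pi}{2(s-1)} .
\]
\end{claim}
Take $\lambda=is$, and normalize the initial data of the solutions in Lemma \ref{lem:weyl} to have unit length. Any subsequential limit $y$ is a non-zero solution for the coefficients \eqref{eq:limit}, with $\Phi\geq0$. By \eqref{eq:flux}, $\dot y\in L^2(0,\infty)$. So $y=O(\sqrt t)$, and $Qy$ is integrable on $(0,\infty)$. Thus $P\dot y$ has a limit at $+\infty$, which must be zero, and
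\[
 (P\dot y)(t)=\int_t^\infty Qy .
\]
In particular $\dot y=O(t^{-5/2})$, so $y$ is bounded on $[0,\infty)$. Since $|P|\geq s$ and $\int_0^\infty tQ\ud t=1$,
\[
 \sup_{t\geq0}|y(t)-y(0)|\leq\frac1s\sup_{t\geq0}|y(t)| .
\]
Therefore $y(0)\neq0$ and $|y(t)/y(0)-1|\leq1/(s-1)$ for $t\geq0$. As $\int_0^\infty Q\ud t=\pi/2$, the estimate at $is$ follows. For $\lambda=-is$ the same argument applies on $(-\infty,0]$, where $(P\dot y)(0)=-\int_{-\infty}^0Qy$. The claim is proved.

\medskip
The hyperbolic distance between $is$ and $-is$ in $\CC\setminus(-\infty,0]$ does not depend on $s$. By the Schwarz--Pick lemma, the hyperbolic distance between $m_j(is)$ and $m_j(-is)$ in the upper half-plane is bounded uniformly in $j$ and $s$. By Claim \ref{clm:m}, however, these points can be made arbitrarily close to the distinct boundary points $-\pi/2$ and $\pi/2$. This is a contradiction.
\end{proof}

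\subsection{Arbitrary cores}
\begin{theorem}\label{thm:noswirl}
Let $u$ be a smooth axisymmetric steady flow without swirl. Let $\mathcal D\subset\{r>0\}$ be a closed disc, bounded by a closed streamline, on which $\varpi\neq0$. Then the solid torus generated by $\mathcal D$ is unstable.
\end{theorem}
\begin{proof}
We may assume that $\Delta^*\psi>0$ on $\mathcal D$ and that $\min_{\mathcal D}\psi=0$. The function $\psi$ is constant on $\partial\mathcal D$ and has no interior local maximum. Hence $\mathcal Z=\{\psi=0\}$ is a compact subset of the interior. If $\mathcal Z$ contains an elliptic or a circular centre, we apply Theorem \ref{thm:centre} or Proposition \ref{prop:circ}.

Otherwise $\nabla^2\psi$ has rank one on $\mathcal Z$. The eigenline $\ell(x)$ of its larger eigenvalue is then continuous on $\{\psi\leq h\}$ for small $h>0$. By Sard's theorem there are regular values $h_j\downarrow0$. Let $\Gamma_j$ be a component of $\{\psi=h_j\}$. It is a closed streamline, and by the maximum principle the disc which it bounds lies in $\{\psi\leq h_j\}$.

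So $\ell$ has degree zero on $\Gamma_j$, as a map to the projective line, whereas the tangent line has degree $\pm2$. The two lines therefore coincide at some $x_j\in\Gamma_j$. A subsequence of $(x_j)$ satisfies the hypotheses of Proposition \ref{prop:par}.
\end{proof}

\section{A vortex without exponential growth}\label{sec:neutral}
For $\delta\in\RR$, let $\psi$ be the analytic solution near $(1,0)$ of the Cauchy problem
\begin{equation}\label{eq:ck}
 \Delta^*\psi=2r^2-\delta^2\psi,\qquad \psi(r,0)=\tfrac18(r^2-1)^2,\qquad\partial_z\psi(r,0)=0 .
\end{equation}
It exists by the Cauchy--Kovalevskaya theorem. By \eqref{eq:gs}, it defines a steady flow with $u_\theta=\delta\psi/r$ and
\begin{equation}\label{eq:om}
 \omega=\delta u-2\partial_\theta .
\end{equation}
At $(1,0)$ we have $\psi=0$, $\nabla\psi=0$ and $\nabla^2\psi=\Id$. Thus the next statement implies Theorem \ref{thm:C}.

\begin{theorem}\label{thm:neutral}
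For every sufficiently small $\delta\neq0$ there is $h>0$ such that every solution of \eqref{eq:bas} in the solid torus $\{\psi\leq h\}$ satisfies $\limsup_{t\to\infty}t^{-1}\log|b(t)|\leq0$.
\end{theorem}
\begin{proof}
On the central circle we are in the setting of Section \ref{sec:centre} with $a=1$ and $c=0$. If $\xi\cdot\omega=0$, then $\xi$ and $w$ rotate rigidly. Otherwise, in the frame rotating with $k$, system \eqref{eq:beta} has the constant matrix $2J(kk^t/d-\Id)$. Its determinant is $4/d>0$. In both cases $b$ is bounded.

For the other trajectories we straighten the flow. By the isochore Morse lemma \cite{CV}, there are smooth coordinates $(\rho\cos\alpha,\rho\sin\alpha)$ near the centre in which $r\ud r\wedge\mathrm dz=\rho\ud\rho\wedge\mathrm d\alpha$ and $\psi$ is a smooth function of $\rho^2$. Their differential at the centre is a rotation. The meridional flow becomes
\[
 \dot\rho=0,\qquad\dot\alpha=\nu(\rho)=1+\tfrac12\nu_2\rho^2+O(\rho^4).
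\]
For $\delta=0$ we have $\psi=\frac12(1+2s)z^2+\frac12s^2$, where $s=(r^2-1)/2$. The area enclosed by the level $\psi=h$ is
\[
 \pi\rho^2=2\int_{s^2\leq2h}\sqrt{\frac{2h-s^2}{1+2s}}\ud s=2\pi h+\tfrac32\pi h^2+O(h^3),
\]
which gives $\nu_2=-\frac32$. The number $\nu_2$ depends continuously on the $4$-jet of $\psi$, and hence on $\delta$. We fix $\delta\neq0$ so small that
\begin{equation}\label{eq:small}
 |\delta^2+2\nu_2|>\delta^2 .
\end{equation}

Let $V(\rho)$ be the mean over $\alpha$ of $\dot\theta=\delta\psi/r^2=\frac12\delta\rho^2+O(\rho^3)$. The solution of $\nu\,\partial_\alpha f=\delta\psi/r^2-V$ with zero mean is smooth and is $O(\rho^3)$. Put $\varphi=\theta-f$. In the coordinates $(\rho,\alpha,\varphi)$,
\[
 u=\nu\,\partial_\alpha+V\partial_\varphi,\qquad\partial_\theta=\partial_\varphi .
\]
The Euclidean metric $g$ has the same volume form as $g_0=\mathrm d\rho^2+\rho^2\mathrm d\alpha^2+\mathrm d\varphi^2$, and $g=(1+O(\rho))g_0$ in the sense of quadratic forms. Let $X=\nu'\partial_\alpha+V'\partial_\varphi$, and regard $\xi$ as a covector. By \eqref{eq:w}, in these coordinates
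\begin{equation}\label{eq:flat}
 \xi=\eta+\big(\mu-t\,\eta(X)\big)\mathrm d\rho,\qquad \dot w=w^\rho X+\eta(\omega)\,b,
\end{equation}
where $\mu\in\RR$ and $\eta$ is a constant combination of $\mathrm d\alpha$ and $\mathrm d\varphi$. Since $|\xi|$ is bounded below and $|b|=|w|/|\xi|$, it suffices to estimate $w$.

Suppose that $\eta=0$ or $\eta(X)\neq0$. Then \eqref{eq:flat} has the form $\dot w=(N+o(1))w$ as $t\to\infty$, with a constant nilpotent matrix $N$. Such a matrix is conjugate to matrices of arbitrarily small norm. By Gronwall's inequality, $w$ grows subexponentially.

It remains to consider $\eta\neq0$ with $\eta(X)=0$. After scaling $\xi$, we have $\eta=\rho(V'\mathrm d\alpha-\nu'\mathrm d\varphi)$. Let $|\cdot|_0$ denote the norm of $g_0$. By \eqref{eq:om}, as $\rho\to0$,
\[
 |\eta|_0^2=|X|_0^2=(\delta^2+o(1))\rho^2,\qquad \eta(\omega)=(\delta^2+2\nu_2+o(1))\rho^2 .
\]
The plane $\ker\xi$ is now constant. Choose in it a $g_0$-orthonormal basis $E_1=X/|X|_0$, $E_2$. Then $E_1^\rho=0$ and $|E_2^\rho|=|\eta|_0/|\xi|_0$.

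Let $\Omega$ be the area form on $\ker\xi$ for which $\xi\wedge\Omega$ is the volume form. The second formula of \eqref{eq:w} says that $\Omega(b,\cdot)=g(w,\cdot)/|\xi|^2$ on $\ker\xi$. So the map $w\mapsto b$ is traceless, and its matrix is $\pm|\xi|_0^{-1}(J+O(\rho))$, uniformly in $\mu$. Consequently, $w$ solves a traceless system of period $2\pi/\nu$ of the form
\[
 \dot w=\varepsilon\,(B+o(1))\,w,\qquad
 B=\pm\delta^2\begin{pmatrix}0&1\\0&0\end{pmatrix}\pm(\delta^2+2\nu_2)J,\qquad
 \varepsilon=\frac{\rho^2}{|\xi|_0}\leq\frac{\rho^2}{|\eta|_0}=O(\rho).
\]
Here $o(1)$ refers to $\rho\to0$ and is uniform in $t$ and $\mu$. By \eqref{eq:small}, $\det B>0$ for every choice of the signs. For small $\rho$ and all $\mu$, the monodromy $\Id+2\pi\varepsilon(B+o(1))$ thus has non-real eigenvalues. Its determinant is one, so $w$ is bounded.
\end{proof}

The mechanism is the following. The shear of the swirl drives the resonant wave vectors of Proposition \ref{prop:circ} out of resonance. By \eqref{eq:small}, it is still too weak to cause the instability of Leibovich and Stewartson \cite{LS}.

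\section{The linearized Euler equations}\label{sec:wkb}
We include the standard passage from \eqref{eq:bas} to the group $e^{tL}$, following \cite{FV91,LH91,VV}. For isovortical perturbations of periodic flows see \cite{Thoren}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $(x,\xi,b)$ satisfy \eqref{eq:unst}, with $|b(0)|=1$, and fix $T>0$. Let $\phi$ be a smooth function with $\|\phi\|_{L^2}=1$, supported in a small ball around $x(0)$. Solve \eqref{eq:bas} with the data $(y,\xi(0),\phi(y)b(0))$ for $y$ in this ball. This defines fields $\Xi(t,\cdot)$ and $B(t,\cdot)$. We have $\Xi=\nabla\Sigma$, where $\Sigma$ is the function $\xi(0)\cdot y$ transported by the flow. If the ball is small, then $B(t,\cdot)$ is supported in $\mathcal O$ for $0\leq t\leq T$, we have $\Xi\cdot\omega\neq0$ on its support, and
\[
 \|B(T,\cdot)\|_{L^2}\geq\tfrac12ce^{\sigma T}.
\]

For a smooth compactly supported field $A\perp\Xi$ put
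\[
 \mathcal W_\varepsilon A=\varepsilon\curl\Big(i\,\frac{\Xi\times A}{|\Xi|^2}\,e^{i\Sigma/\varepsilon}\Big)=(A+\varepsilon A_1)e^{i\Sigma/\varepsilon},
\]
where $A_1$ does not depend on $\varepsilon$. For a smooth compactly supported scalar $f$, the field $f\,\Xi\,e^{i\Sigma/\varepsilon}$ is a gradient up to $O(\varepsilon)$. Hence \eqref{eq:bas} gives $(\partial_t-L)\mathcal W_\varepsilon B=O(\varepsilon)$ in $L^2$, uniformly on $[0,T]$.

At $t=0$ let $A=\Xi\times B/(\Xi\cdot\omega)$. Then $A\times\omega-B$ is parallel to $\Xi$, so
\[
 v_\varepsilon:=\mathbf P(\mathcal W_\varepsilon A\times\omega)=\mathcal W_\varepsilon B(0,\cdot)+O(\varepsilon).
\]
Thus $v_\varepsilon\in\mathcal X_{\mathcal O}$, $\|v_\varepsilon\|_{L^2}\to1$, and $v_\varepsilon\to0$ weakly. By Duhamel's formula,
\[
 \liminf_{\varepsilon\to0}\|e^{TL}v_\varepsilon\|_{L^2}\geq\tfrac12ce^{\sigma T}.
\]
This bounds from below both the essential norm of $e^{TL}$ and the norm of its restriction to $\mathcal X_{\mathcal O}$, for every $T>0$. The first assertion follows from the spectral radius formula. The second follows from the uniform boundedness principle, applied to the families $(e^{-\sigma't}e^{tL})_{t\geq0}$ for a sequence $\sigma'\uparrow\sigma$.
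\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Rings without swirl}
\begin{example}
The rings of Fraenkel and Berger \cite{FB} solve $-\Delta^*\psi=r^2f(\psi)$, where $f=0$ on $(-\infty,0]$ and $f>0$ on $(0,\infty)$. The core $\{\psi>0\}$ is bounded, and $\psi\leq0$ on the axis. Suppose that $f$ is smooth on $(0,\infty)$. A component of a regular positive level of $\psi$ is a closed streamline, and by the minimum principle the disc which it bounds lies in the core. Hence Theorem \ref{thm:A} applies to every such ring. This covers Hill's vortex, the whole Norbury family \cite{Norbury}, and the rings with $f(\psi)=c\,\psi_+^p$ whose axisymmetric stability is proved in \cite{Cao}.
\end{example}

\begin{example}
Centres which are not elliptic do occur, even for constant $\varpi/r$. The function $\psi=\frac12r^2z^2+\frac18(r^2-1)^2$ solves $\Delta^*\psi=2r^2$ and has a circular centre at $(1,0)$. The analytic solution of $\Delta^*\psi=r^2$ with $\psi=z^4$ and $\partial_r\psi=0$ on $r=1$ equals $z^4+(\frac12+o(1))(r-1)^2$ near $(1,0)$. It has a parabolic centre there.
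\end{example}

\subsection{Rings with swirl}
\begin{example}\label{ex:hicks}
The spherical vortices of Hicks and Moffatt \cite{Moffatt} are given in the unit ball by $\psi=G(s)r^2/s^2$ and $u_\theta=\delta\psi/r$, where $s^2=r^2+z^2$ and $\delta\neq0$. The function $G\not\equiv0$ vanishes at $0$ and $1$ and solves
\[
 G''=2s^{-2}G-\delta^2G+As^2
\]
with a constant $A$. Let $|G|$ attain its maximum at $s_0$. Then $(s_0,0)$ is a centre with non-zero swirl, and $\nabla^2\psi=\operatorname{diag}(G'',-2G/s_0^2)$ there.

Suppose that $G''(s_0)=0$. Then also $G'''(s_0)=0$, and differentiating the equation gives $A=2G(s_0)/s_0^4$. Differentiating once more gives $G^{(4)}(s_0)=16G(s_0)/s_0^4$, which is impossible at a maximum of $|G|$. So the centre is non-degenerate. By Theorem \ref{thm:B}, each of these vortices is unstable, however strong its swirl.
\end{example}

\end{document}
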